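\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=72pt]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathrm i}
\newcommand{\dif}{\,\mathrm d}

\title[The optimal exponent for small values of diagonal forms]{The optimal exponent for small values of indefinite diagonal quadratic forms in at least five variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a real diagonal quadratic form of signature $(r,s)$, where $r\ge s\ge1$ and $d=r+s\ge5$. We prove that $|Q[m]|<\eps$ has a non-trivial integral solution of size $O(\eps^{-2/k-\delta})$, where $k=\min(4,s,d-4)$, and that the exponent $2/k$ is best possible unless $s=1$ and $r\ge5$. In those remaining signatures the optimal exponent is at most $43/22$, and as $r\to\infty$ it converges to the optimal exponent in Heilbronn's problem on $\alpha n^2$ modulo one. Thus the exponent of Buterus, G\"otze and Hille is lowered in every signature with $d\ge6$, while the exponent $2$ of Birch and Davenport for $d=5$ is sharp.
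\end{abstract}

\maketitle

\section{Introduction}

The quantitative Oppenheim problem asks how large an integer point must be for an indefinite quadratic form to be small there. We study it for diagonal forms $Q[m]=q_1m_1^2+\dots+q_dm_d^2$ with $r$ positive and $s$ negative real coefficients, where $r\ge s\ge1$ and $d=r+s\ge5$. After rescaling, the task is to find a small $m\in\Z^d\setminus\{0\}$ with
\begin{equation}\label{eq:ineq}
 |Q[m]|<1 .
\end{equation}
We assume $|q_i|\ge1$, as otherwise a unit vector will do, and write $q=\max|q_i|$ and $|Q|=|q_1\cdots q_d|$. Let $\theta(r,s)$ be the infimum of all $\theta\ge0$ such that, for every such form, \eqref{eq:ineq} has a non-trivial solution with
\[
 |q_1|m_1^2+\dots+|q_d|m_d^2\ll_{d,\theta}q^{1+2\theta}.
\]
Setting variables equal to zero shows that $\theta(r,s)$ is non-increasing in $r$ and $s$. We determine this exponent for all signatures outside one family.

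\subsection{The Results of Birch--Davenport and Buterus--G\"otze--Hille}
For $d=5$, Birch and Davenport \cite{BD} found a solution with $\sum|q_i|m_i^2\ll_\delta|Q|^{1+\delta}$. Hence $\theta(r,s)\le2$ in every signature. Buterus, G\"otze and Hille \cite[Theorem 1.3]{BGH} combined that method with Schlickewei's bound \cite{Schl85} for zeros of integral forms. They obtained $\theta(r,s)\le\beta(r,s)$, where
\[
 2\beta(r,s)=\begin{cases} r/s& \text{if } r\ge s+3,\\ (s+2)/(s-1)&\text{if } r\in\{s+1,s+2\},\\ (s+1)/(s-2)&\text{if } r=s.\end{cases}
\]

\subsection{Main Result: The Optimal Exponent}

\begin{theorem}\label{th:main}
Let $k=\min(4,s,d-4)$. Then $\theta(r,s)\le2/k$. Equality holds if $s\ge2$ or $d=5$, even if only integral forms with coefficients of comparable size are admitted.
\end{theorem}

The table compares our results with the best exponent obtainable by applying \cite{BGH} to $Q$ or to a restriction of $Q$. Its last row comes from Theorem \ref{th:lorentz} below.
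\[
\begin{array}{l|c|c}
\text{signature}&\text{previous exponent}&\theta(r,s)\\ \hline
(3,2),\ (4,1)&2&2\\
(3,3),\ (4,2)&2&1\\
(r,2),\ r\ge5&5/4&1\\
(4,3),\ (5,3)&5/4&2/3\\
(r,3),\ r\ge6&1&2/3\\
(4,4)&5/4&1/2\\
(r,s),\ s\ge4&\ge 1/2+3/(2s)&1/2\\ \hline
(r,1),\ r\ge5&2&\le 43/22
\end{array}
\]
The upper bound follows from a statement which involves only the determinant and allows boxes of any shape.

\begin{theorem}\label{th:box}
Let $r,s\le4$, $d=r+s\ge5$ and $\delta>0$. There is a constant $C_\delta$ with the following property. If $P_1\ge\dots\ge P_d>0$ and
\[
 P_5\cdots P_d\ge C_\delta|Q|^{1/2+\delta},
\]
then \eqref{eq:ineq} has a non-trivial solution with $|q_i|m_i^2\le P_i^2$ for all $i$. In particular, there is a non-trivial solution with
\[
 |q_1|m_1^2+\dots+|q_d|m_d^2\ll_\delta|Q|^{\frac1{d-4}+\delta}.
\]
\end{theorem}

We do not determine $\theta(r,1)$ for $r\ge5$, but we identify the obstacle. Let $\lambda$ be the infimum of all $\mu$ such that, for every $\alpha\in\R$ and $C\ge1$, there is an integer $n$ with
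\begin{equation}\label{eq:heil}
 1\le n\ll_\mu C^{\mu},\qquad \operatorname{dist}(\alpha n^2,\Z)<1/C .
\end{equation}
Taking $\alpha=1/C$ with $C$ prime gives $\lambda\ge1$. Heilbronn \cite{Hei} proved $\lambda\le2$ and Zaharescu \cite{Zah} proved $\lambda\le7/4$. The conjecture $\lambda=1$ goes back to Hardy and Littlewood.

\begin{theorem}\label{th:lorentz}
For $r\ge5$ we have
\[
 \max\Big(\lambda,\frac r{r-1}\Big)\le\theta(r,1)\le\frac{2+5\lambda}{2+2\lambda}\le\frac{43}{22}.
\]
Moreover, $\lim_{r\to\infty}\theta(r,1)=\lambda$.
\end{theorem}

So a determination of all the remaining exponents would solve Heilbronn's problem. Although $\theta(r,s)$ was defined uniformly in $Q$, it is also the optimal exponent for fixed forms.

\begin{corollary}\label{cor:fixed}
If $\theta>\theta(r,s)$, then for every diagonal form $Q$ of signature $(r,s)$ and all $0<\eps\le1$ the inequality $|Q[m]|<\eps$ has an integral solution with $0<\|m\|\ll_{Q,\theta}\eps^{-\theta}$. If $0\le\theta<\theta(r,s)$, this fails for some $Q$.
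\end{corollary}

\subsection{Related Results and Further Remarks}
For integral forms the basic bound is that of Cassels \cite{Cas}. In the sharp form due to Ou and Williams \cite{OW}, it says that an equation $\sum f_im_i^2=0$ with non-zero integer coefficients which has a non-trivial integral solution has one with
\begin{equation}\label{eq:OW}
 0<\sum|f_i|m_i^2\le2\prod|f_i| .
\end{equation}
See \cite{BrD} for further results. For integral forms which need not be diagonal, Schmidt \cite{Sch85} showed that the exponent $r/(2s)$ cannot be lowered. Diagonal forms therefore behave differently, and Theorem \ref{th:main} improves on Schlickewei's bound for them even when the coefficients are integers.

Schmidt \cite{Sch79} obtained the exponent $1/2+\delta$ for integral diagonal forms when $r$ and $s$ are large in terms of $\delta$; see \cite{Schl79} for inequalities. By Theorem \ref{th:main}, four coefficients of each sign are necessary and sufficient for this. Effective bounds for general real forms, with larger exponents, are proved in \cite{BGHM}.

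\subsection{Sketch of Proof}
If there is no small solution, then a product of theta series is large on a set of frequencies $t$ away from the origin. From Birch and Davenport we take the following dichotomy for the rational approximants of $q_it$ and $q_jt$: either there are few of them, or their ratio is constant. We also use their passage from such \emph{coupled} approximants to an integral form on a sublattice. The term, and the idea of coupling further coordinates to a block which is already coupled, are from \cite{BGH}.

Two things are done differently. First, we do not try to couple all coordinates. A coupled block is treated as one new coordinate, and the dichotomy is applied to it again. For $d\le8$ this gives square-root cancellation on average, up to a factor which measures the same problem for an integral form on the block (Proposition \ref{prop:cell}). Secondly, we do not use Schlickewei's theorem. The same estimate proves the required bound for integral forms by induction on $d$ (Section \ref{sec:rational}).

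The lower bounds come from subforms which are anisotropic at different primes (Section \ref{sec:lower}). Section \ref{sec:lorentz} treats the signature $(r,1)$.

\section{Fourier Analysis and Theta Series}\label{sec:fourier}

Implied constants may depend on $d$ and on the fixed small parameters $\delta,\eta$. We write $e(x)=\exp(2\pi\iu x)$. The notation $A\lesssim B$ means that $A\ll_\rho\max(1,P)^\rho B$ for every $\rho>0$, where $P$ is the longest side of the box under consideration.

\subsection{Boxes and Integral Models}
A \emph{box} is a tuple $\bP=(P_1,\dots,P_d)$ of positive numbers. The pair $(Q,\bP)$ is \emph{void} if \eqref{eq:ineq} has no non-trivial solution with $|q_i|m_i^2\le P_i^2$ for all $i$. For $d\ge4$ put
\[
 \Delta(Q,\bP)=|Q|^{-1/2}\times(\text{product of the $d-4$ smallest }P_i).
\]
We write $(Q_I,\bP_I)$ for the restriction to a set $I$ of indices. The pair is \emph{standard} if $P_1=\dots=P_5=P=\max P_i$ and $q_1,\dots,q_5$ do not all have the same sign. We set
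\[
 N_i=P_i|q_i|^{-1/2},\qquad V=N_1\cdots N_d,
\]
so that $V=P^4\Delta(Q,\bP)$ for a standard pair.

\begin{definition}
Let $|I|\ge5$. A \emph{model} of $(Q,\bP)$ on $I$ consists of a non-singular integral form $G[n]=\sum_{i\in I}g_in_i^2$, a box $\bR=(R_i)_{i\in I}$, numbers $\ell_i\in\N$ and a real $c>0$, such that the numbers $c_i=q_i\ell_i^2/g_i$ satisfy
\[
 c/3\le c_i\le3c,\qquad c_iR_i^2\le P_i^2,\qquad \sum_{i\in I}|c_i-c|R_i^2\le\frac12 .
\]
The model is \emph{exact} if $c\in\N$ and $c_i=c$ for all $i\in I$.
\end{definition}

Suppose that $|g_i|n_i^2\le R_i^2$ for $i\in I$. Put $m_i=\ell_in_i$ on $I$ and $m_i=0$ elsewhere. Then
\begin{equation}\label{eq:lift}
 |q_i|m_i^2\le P_i^2,\qquad |Q[m]-cG[n]|\le1/2 .
\end{equation}
Hence models of a void pair are void. An exact model of a model of $(Q,\bP)$ is again a model of $(Q,\bP)$: one multiplies the two values of $c$ and of each $\ell_i$.

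\subsection{Estimates for Theta Series}
Assume that all $N_i\ge2$, and put
\[
 S_i(t)=\sum_{m\in\Z}e(q_itm^2)\exp(-2\pi m^2/N_i^2).
\]
For each $t$ choose, by a fixed rule, a pair $(a_i,y_i)\in\Z^2\setminus\{0\}$ minimizing $|y(q_it+\iu N_i^{-2})-a|$. This is a shortest vector in a planar lattice of covolume $N_i^{-2}$, so its squared length is at most $2N_i^{-2}<1$. We may thus take $y_i\ge1$. The integer $a_i$ is coprime to $y_i$ and is a nearest integer to $y_iq_it$. Put
\[
 \xi_i=\frac{a_i}{q_iy_i},\qquad \omega_i=\big(P_i^{-4}+(t-\xi_i)^2\big)^{1/2}.
\]
The minimal length is $|q_i|y_i\omega_i$. Consequently
\begin{equation}\label{eq:ranges}
 P_i^2\omega_i\ge1,\qquad |q_i|y_i^2\omega_i\le2,\qquad y_i\le2N_i,\qquad \tfrac23\le\xi_i/t\le2\ \text{ if }a_i\ne0 .
\end{equation}

\begin{lemma}\label{lem:weyl}
We have
\[
 |S_i(t)|\ll N_i(y_iP_i^2\omega_i)^{-1/2}=N_i^{1/2}(|q_i|y_i^2\omega_i)^{-1/4}(P_i^2\omega_i)^{-1/4}.
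\]
\end{lemma}

\begin{proof}
The function $\vartheta(z)=\sum_m e(m^2z)$ is a holomorphic modular form of weight $1/2$ for $\Gamma_0(4)$. Hence $(\operatorname{Im}z)^{1/4}|\vartheta(z)|\ll\max_{\gamma\in\mathrm{SL}_2(\Z)}(\operatorname{Im}\gamma z)^{1/4}$, that is, $|\vartheta(z)|\ll\max_{(a,y)\ne0}|yz-a|^{-1/2}$. Take $z=q_it+\iu N_i^{-2}$.
\end{proof}

Let $\Gamma(a/h)=h^{-1}\sum_{x\bmod h}e(ax^2/h)$. For $(a,h)=1$ this Gauss sum has modulus $h^{-1/2}$, $0$ or $(2/h)^{1/2}$, according as $h$ is odd, $h\equiv2\pmod4$ or $4\mid h$. Put
\[
 J_i(u)=\int_\R e(q_iux^2)\exp(-2\pi x^2/N_i^2)\dif x=N_i(2-2\iu q_iN_i^2u)^{-1/2}.
\]

\begin{lemma}\label{lem:poisson}
Let $q_i\xi=a/h$ with $a\in\Z$ and $h\in\N$. If $\Lambda\ge1$ and $h(1+P_i^2|u|)\le N_i/\Lambda$, then
\[
 S_i(\xi+u)=\Gamma(a/h)J_i(u)+O\big(N_i\exp(-\Lambda^2)\big).
\]
\end{lemma}

\begin{proof}
Apply Poisson summation in each residue class modulo $h$. The frequency $0$ gives the main term. For $\nu\ne0$, the frequency $\nu/h$ contributes at most
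\[
 N_i\exp\Big(-\frac{\pi\nu^2N_i^2}{2h^2(1+P_i^4u^2)}\Big)\le N_i\exp(-\nu^2\Lambda^2).\qedhere
\]
\end{proof}

\subsection{Counting via Integration}
We shall derive contradictions from the following assumption.

\begin{assumption}\label{ass}
The pair $(Q,\bP)$ is standard and $(Q,(\log P)\bP)$ is void. For a fixed $0<\delta<1$ we have $N_i\ge P^\delta$ for all $i$. Moreover $V\ge P^4$, and $P$ is sufficiently large in terms of $\delta$ and $d$.
\end{assumption}

\begin{lemma}\label{lem:count}
Under Assumption \ref{ass} the following hold, with $L=P^{\delta/3}$.
\begin{enumerate}
\item[(a)] $\mathfrak J:=\int_{|u|\le LP^{-2}}J_1\cdots J_d\dif u\asymp VP^{-2}$.
\item[(b)] If $Q$ is integral, then $\int_1^2S_1\cdots S_d\dif t\le2$.
\item[(c)] Let $\mathcal F$ be the set of $t\in(P^{-2},1]$ at which some $a_i\ne0$. Then $\int_{\mathcal F}|S_1\cdots S_d|\dif t\gg VP^{-2}$.
\end{enumerate}
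\end{lemma}

\begin{proof}
(a) We have $J_1\cdots J_d\ll V(1+P^2|u|)^{-5/2}$, so extending the integral to $\R$ costs $o(VP^{-2})$. The full integral equals $2^{-d/2}VP^{-2}\phi(0)$. Here $\phi$ is the density of $\sum\operatorname{sgn}(q_i)(P_i/P)^2X_i^2$, and the $X_i$ are independent centred Gaussians of variance $1/(4\pi)$. The sum of the first five terms has an everywhere positive density, since both signs occur. Thus $\phi(0)>0$. By dominated convergence $\phi(0)$ is continuous in the ratios $P_i/P\in[0,1]$, $i\ge6$. Compactness gives $\phi(0)\asymp1$.

(b) The integral is the sum of the weights $w(m)=\exp(-2\pi\sum m_i^2/N_i^2)$ over the zeros of $Q$. The origin contributes $1$, and the points outside the box $(\log P)\bP$ have total weight $o(1)$.

(c) Let $K(t)=1-|t|+\sin(2\pi|t|)/(2\pi)$. Selberg's minorant
\[
 \int_{-1}^1K(t)e(tx)\dif t=\frac{\sin^2\pi x}{\pi^2x^2(1-x^2)}
\]
is bounded, equals $1$ at $x=0$, and is non-positive for $|x|\ge1$. As in (b), we get $\int_{-1}^1KS_1\cdots S_d\dif t\le2$. By Lemma \ref{lem:poisson}, the range $|t|\le LP^{-2}$ contributes $(1+o(1))\mathfrak J$. Where all $a_i$ vanish, Lemma \ref{lem:weyl} gives $S_1\cdots S_d\ll V(P^2|t|)^{-5/2}$, so such points outside that range contribute $o(VP^{-2})$. Since $VP^{-2}\ge P^2$ and $S_i(-t)=\overline{S_i(t)}$, the claim follows.
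\end{proof}

\section{Coupling via Diophantine Approximation}\label{sec:coupling}

In this section all $N_i\ge2$, so that $|q_i|\le P^2$. We consider measurable sets $E\subset(T/2,T]$ in two settings:
\begin{enumerate}
\item[(R)] $Q$ is real and $P^{-2}\le T\le1$;
\item[(Z)] $Q$ is integral and $T=2$. Here no $a_i$ vanishes.
\end{enumerate}

\subsection{The Dichotomy}
Let $c\ne0$, $Y\ge1$ and $\Omega>0$, with $|c|,Y\le P^{O(1)}$. In setting (Z) we require $c\in\Z$. An \emph{approximation} on $E$ with parameters $(c,Y,\Omega)$ assigns to each $t\in E$ integers $a,y$ such that, with $\xi=a/(cy)$,
\[
 1\le y\le Y,\qquad 0<\xi\le2T,\qquad |t-\xi|\le\Omega .
\]
Its \emph{density} is $\sigma=|c|Y^2\Omega$. There are at most $2T|c|Y^2$ possible pairs $(a,y)$, whence
\begin{equation}\label{eq:single}
 |E|\ll T\sigma .
\end{equation}

\begin{definition}
In setting {\rm(R)}, two approximations are \emph{coupled} on $E$ if $\xi/\xi'$ is constant on $E$. In setting {\rm(Z)}, they are \emph{coupled} if $\xi=\xi'$ throughout $E$.
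\end{definition}

The next lemma is a version of \cite[Lemma 14]{BD}, combined with the divisor bound.

\begin{lemma}\label{lem:pair}
If two approximations of densities $\sigma,\sigma'$ are not coupled on $E$, then $|E|\lesssim T\sigma\sigma'$.
\end{lemma}

\begin{proof}
The integer points $(u,v)=(ay',a'y)$ satisfy $u/c=\xi yy'$ and $v/c'=\xi'yy'$. So they lie in the parallelogram
\[
 |u/c|\le2TYY',\qquad |u/c-v/c'|\le(\Omega+\Omega')YY'.
\]
In setting (Z) it also contains the integer point $(c,c')$. In either setting it therefore contains two linearly independent integer points, as well as the origin. Triangulating the convex hull of its integer points shows that their number is bounded by a constant times its area. This is $\ll|cc'|T(YY')^2(\Omega+\Omega')$.

Since $0<|u|,|v|\le P^{O(1)}$, each point arises from $\lesssim1$ quadruples $(a,y,a',y')$. Each quadruple belongs to a set of $t$ of measure at most $2\min(\Omega,\Omega')$. Multiplying these bounds proves the lemma.
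\end{proof}

\subsection{Localization to Cells}
Suppose that on $E$ we have $Y_i/2<y_i\le Y_i$ and $\Omega_i/2<\omega_i\le\Omega_i$, and that the set $Z=\{i:a_i=0\}$ is constant. Each index $i\notin Z$ then gives an approximation with parameters $(q_i,Y_i,\Omega_i)$. We call $E$ a \emph{cell} if, in addition, $y_i/y_j$ is constant on $E$ whenever $i,j\notin Z$ are coupled on $E$.

\begin{lemma}\label{lem:cells}
The interval $(T/2,T]$ is a union of $\lesssim1$ disjoint cells.
\end{lemma}

\begin{proof}
By \eqref{eq:ranges}, a splitting into $O((\log P)^{2d})$ sets fixes dyadic $Y_i,\Omega_i$ and the set $Z$. If $i,j$ are coupled on one of these sets, then $Ba_iy_j=Aa_jy_i$ there, with fixed non-zero integers $A,B$ of size $P^{O(1)}$. By coprimality, $y_i/(y_i,y_j)$ divides $B$ and $y_j/(y_i,y_j)$ divides $A$. So $y_i/y_j$ takes $\lesssim1$ values, and we split the set accordingly.

Further pairs may become coupled on the pieces, in which case we repeat the step. Along a chain of subdivisions each pair is treated at most once.
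\end{proof}

\subsection{The Contribution of a Cell}
The following estimate is the main step of the proof.

\begin{proposition}\label{prop:cell}
Let $5\le d\le8$, and let $E$ be a cell on which not all $a_i$ vanish. Then
\[
 \int_E|S_1\cdots S_d|\dif t\lesssim(VD)^{1/2},
\]
where $D$ is one of the following:
\begin{enumerate}
\item[(i)] $D=1$;
\item[(ii)] $D=\Delta(Q_I,\bP_I)$, where $5\le|I|<d$;
\item[(iii)] $D=\Delta(G,\bR)$ for a model, with all $R_i\le P^2$, on a set of mutually coupled indices.
\end{enumerate}
In setting {\rm(Z)} the model is exact. If $d=6$ and all $P_i$ are equal, then the $R_i$ may be taken equal.
\end{proposition}

\begin{proof}
Put $\sigma_i=|q_i|Y_i^2\Omega_i\ll1$ and $\Xi=|E|\prod_i\sigma_i^{-1/4}$. By Lemma \ref{lem:weyl},
\begin{equation}\label{eq:Xi}
 \int_E|S_1\cdots S_d|\dif t\ll V^{1/2}\,\Xi\prod_i(P_i^2\Omega_i)^{-1/4}\le V^{1/2}\,\Xi .
\end{equation}
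For $j\in Z$ we have $\xi_j=0$, and so
\begin{equation}\label{eq:Z}
 \sigma_j\gg|q_j|\max(T,P_j^{-2}).
\end{equation}
Consider any approximation of density $\sigma$, and an index $j$ which either lies in $Z$ or is not coupled with it. Then
\begin{equation}\label{eq:two}
 |E|\lesssim\sigma\sigma_j .
\end{equation}
For $j\in Z$ this follows from \eqref{eq:single} and \eqref{eq:Z}, and otherwise from Lemma \ref{lem:pair}.

Partition the indices into classes: the set $Z$, if non-empty, and the equivalence classes of coupling on its complement. Let $I$ be the class of an index $i_0$ with least $\sigma_{i_0}$, and let $n=|I|$. Put $\tau=\min_{j\notin I}\sigma_j$, or $\tau=1$ if $n=d$. Since $d\le8$ and $\tau\ll1$,
\begin{equation}\label{eq:tau}
 \Xi\ll|E|\,\tau^{-(8-n)/4}\prod_{i\in I}\sigma_i^{-1/4}.
\end{equation}

\emph{Case 1: $n\le4$.} Take $j\notin I$ with $\sigma_j=\tau$. At least one of $i_0,j$ is outside $Z$, so \eqref{eq:two} gives $|E|\lesssim\sigma_{i_0}\tau$. Hence $\Xi\lesssim(\sigma_{i_0}/\tau)^{1-n/4}\le1$.

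\emph{Case 2: $n\ge5$ and $I=Z$.} Here $n<d$, and $|E|\ll T\tau$ by \eqref{eq:single}. In \eqref{eq:tau} use $\sigma_i\gg|q_i|T$ for the four indices of $I$ with largest $P_i$, and $\sigma_i\gg|q_i|P_i^{-2}$ for the others. This gives $\Xi^2\ll\Delta(Q_I,\bP_I)$.

\emph{Case 3: $n\ge5$ and $I\ne Z$.} Relabel so that $I=\{1,\dots,n\}$ and $\Omega_1\le\dots\le\Omega_n$. For $i,j\in I$ the ratios $y_i/y_j$, and hence $a_i/a_j$, are constant on $E$. Thus
\[
 a_i=xb_i,\qquad y_i=y\ell_i\qquad(i\in I),
\]
where $x,y\in\N$ depend on $t$, while $(b_i)$ and $(\ell_i)$ are fixed primitive integer vectors. Put
\[
 g_i=b_i\ell_i,\qquad c_i=q_i\ell_i/b_i=q_i\ell_i^2/g_i,\qquad c=c_1 .
\]
Then $\xi_i=x/(c_iy)$. By \eqref{eq:ranges} we get $c/3\le c_i\le3c$ and $(4TP)^{-1}\le c\le2P^3$. In setting (Z) all $c_i$ equal $c$. There $cb_i\in\Z$ for every $i\in I$, so $c\in\N$ by primitivity.

Now regard $(x,y)$ as a single approximation. Its parameters are $(c,Y,\Omega_1)$, where $Y=\max_Ey$, and its density is $\sigma=cY^2\Omega_1$. It is coupled with no index outside $I\cup Z$. By \eqref{eq:single} and \eqref{eq:two},
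\[
 |E|\lesssim\sigma\min(T,\tau)\le\sigma\,T^{(n-4)/4}\tau^{(8-n)/4}.
\]
For $i\in I$ we have $\sigma_i\ge|q_i|\ell_i^2Y^2\Omega_i\gg c|g_i|Y^2\Omega_i$. Insert both bounds into \eqref{eq:tau}. Since $Y\ge1$ and $\Omega_1^4\le\Omega_1\cdots\Omega_4$, we obtain
\[
 \Xi\lesssim|G|^{-1/4}\prod_{i=5}^n\Big(\frac T{c\,\Omega_i}\Big)^{1/4}\ll\Delta(G,\bR)^{1/2},
 \qquad\text{where } R_i^2:=\frac{T}{100\,c\,\Omega_i}.
\]
We check that this is a model. From $\Omega_i\ge P_i^{-2}$ we get $c_iR_i^2\le P_i^2$ and $R_i\le P^2$. Also $|c_i/c-1|=|\xi_1-\xi_i|/\xi_i\le6\Omega_i/T$, so that $\sum|c_i-c|R_i^2\le48/100$.

Finally let $d=6$ and $P_i=P$ for all $i$, and replace every $R_i$ by $R_n$. If $n=5$, this leaves $\Delta(G,\bR)$ unchanged. If $n=6$, it multiplies $\Delta(G,\bR)^{1/2}$ by $(\Omega_5/\Omega_6)^{1/4}\ge(P^2\Omega_6)^{-1/4}$. The product discarded in \eqref{eq:Xi} compensates for this.
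\end{proof}

\section{The Rational Case: Small Zeros of Diagonal Forms}\label{sec:rational}

In this section $Q$ is integral and $5\le d\le8$. Call $Q$ \emph{reduced} if, for every prime $p$, at least three coefficients are not divisible by $p$ and at least five are not divisible by $p^2$. The substitutions in the next proof are classical. What matters here is that they do not decrease $\Delta$.

\begin{lemma}\label{lem:reduce}
The pair $(Q,\bP)$ has an exact model $(G,c^{-1/2}\bP)$ on $\{1,\dots,d\}$ such that $G$ is reduced and $\Delta(G,c^{-1/2}\bP)\ge\Delta(Q,\bP)$.
\end{lemma}

\begin{proof}
If exactly $j\le2$ coefficients are prime to $p$, multiply the corresponding variables by $p$ and divide the form by $p$. This multiplies $|Q|$ by $p^{2j-d}$ and $\Delta$ by $p^{2-j}$.

If exactly $j\le4$ coefficients are not divisible by $p^2$, multiply the corresponding variables by $p$ and divide the form by $p^2$. This multiplies $|Q|$ by $p^{2j-2d}$ and $\Delta$ by $p^{4-j}$.

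Each step decreases the positive integer $|Q|$, so the process ends.
\end{proof}

Define the multiplicative functions
\[
 \varrho(h)=\prod_i\Big(\frac{(h,q_i)}h\Big)^{1/2},\qquad
 A(h)=\sum_{\substack{a\bmod h\\(a,h)=1}}\prod_i\Gamma(aq_i/h)\ll h\varrho(h).
\]

\begin{lemma}\label{lem:series}
If $Q$ is reduced and $|Q|\le P^{2d}$, then $\sum_hh^{5/4}\varrho(h)\lesssim1$ and $\mathfrak S:=\sum_hA(h)\gtrsim1$.
\end{lemma}

\begin{proof}
Let $\nu\ge1$. As $Q$ is reduced, $p^\nu\varrho(p^\nu)\le p^{1-3\nu/2}$. If $p\nmid|Q|$, then $p^\nu\varrho(p^\nu)\le p^{-3\nu/2}$. The first claim follows from the Euler product and the divisor bound.

Next, $\mathfrak S=\prod_p\chi_p$, where $\chi_p=\sum_{\nu\ge0}A(p^\nu)$ is the $p$-adic density of zeros of $Q$. The bounds above give $\chi_p=1+O(p^{-1/2})$ for all $p$, and $\chi_p=1+O(p^{-3/2})$ for $p\nmid|Q|$.

For small $p$, take five coefficients not divisible by $p^2$. The corresponding form has a primitive zero over $\Z_p$, and at this zero some partial derivative has valuation at most $2$. By Hensel's lemma, the other $d-1$ coordinates may be varied freely within their classes modulo $p^5$. So $\chi_p\ge p^{-5(d-1)}$. Altogether $\mathfrak S\gg\prod_{p\mid|Q|}\frac12\gtrsim1$.
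\end{proof}

\begin{proposition}\label{prop:int}
Let $Q$ be integral, and let $(Q,\bP)$ be standard and void. Suppose that $M\ge1$ bounds $\Delta(G,\bR)$ for all exact models on proper subsets of $\{1,\dots,d\}$. Then $\Delta(Q,\bP)\lesssim M$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reduce} we may assume that $Q$ is reduced. As $\Delta\le P^{d-4}$, we may assume that $P$ is large. Dividing the box by $\log P$, we may also assume that $(Q,(\log P)\bP)$ is void.

Suppose that $\Delta(Q,\bP)\ge P^\delta M$ for a fixed $0<\delta<1$, that is, $V\ge P^{4+\delta}M$. Let $I$ omit the single index $i$. Then $V/N_i\le P^4\Delta(Q_I,\bP_I)\le P^4M$. Indeed, the restriction is an exact model if $d\ge6$, and it has $\Delta\le1$ if $d=5$. Thus $N_i\ge P^\delta$, and Assumption \ref{ass} holds.

Let $L=P^{\delta/3}$, and let $\mathfrak M$ be the set of $t\in(1,2]$ within $LP^{-2}$ of a fraction with denominator at most $L$. These arcs are disjoint. By periodicity and Lemmas \ref{lem:poisson}, \ref{lem:count}(a) and \ref{lem:series},
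\[
 \int_{\mathfrak M}S_1\cdots S_d\dif t=\mathfrak J\sum_{h\le L}A(h)+O(1)\gtrsim VP^{-2}.
\]

Let $\mathfrak D$ be the set of $t\in(1,2]$ at which $\xi_1=\dots=\xi_d$. If the common value is $a/h$ in lowest terms, then $y_i=h/(h,q_i)$ and $0<a\le4h$. Lemma \ref{lem:weyl} gives
\[
 S_1\cdots S_d\ll V\varrho(h)(1+P^2|t-a/h|)^{-5/2}.
\]
By Lemma \ref{lem:series}, the set $\mathfrak D\setminus\mathfrak M$ therefore contributes $\lesssim VP^{-2}L^{-1/4}$.

It remains to consider the cells of setting (Z) which are not contained in $\mathfrak D$. On such a cell the indices are not all coupled. By Lemma \ref{lem:cells} and Proposition \ref{prop:cell}, the integral of $|S_1\cdots S_d|$ over these cells is $\lesssim(VM)^{1/2}\le VP^{-2-\delta/2}$.

Hence $\int_1^2S_1\cdots S_d\dif t\gtrsim VP^{-2}\ge P^2$, contrary to Lemma \ref{lem:count}(b).
\end{proof}

\section{Proof of Theorem \ref{th:box} and of the Upper Bound}\label{sec:real}

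\begin{proposition}\label{prop:real}
Let $Q$ be real with $5\le d\le8$, and let $(Q,\bP)$ be standard and void. Suppose that $M\ge1$ bounds $\Delta(Q_I,\bP_I)$ for $5\le|I|<d$, and bounds $\Delta(G,\bR)$ for all models with $\max R_i\le P^2$. Then $\Delta(Q,\bP)\lesssim M$. If $d=6$ and all $P_i$ are equal, only models with equal $R_i$ need be considered.
\end{proposition}

\begin{proof}
Divide the box by $\log P$, and suppose that $V\ge P^{4+\delta}M$ with $P$ large. As in the preceding proof, Assumption \ref{ass} holds. Splitting dyadically in $t$, cover $\mathcal F$ by $\lesssim1$ cells of setting (R) on which not all $a_i$ vanish. Proposition \ref{prop:cell} gives
\[
 \int_{\mathcal F}|S_1\cdots S_d|\dif t\lesssim(VM)^{1/2}\le VP^{-2-\delta/2},
\]
contrary to Lemma \ref{lem:count}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:box}]
We claim that every void pair with $d\ge5$ and at most four coefficients of each sign satisfies
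\begin{equation}\label{eq:void}
 \Delta(Q,\bP)\ll_\rho\max(1,P_5)^\rho\qquad(\rho>0),
\end{equation}
where the sides are in decreasing order. Shortening $P_1,\dots,P_4$ to $P_5$ leaves $\Delta$ unchanged. It also makes the pair standard, because any five coefficients include both signs. Restrictions and models are again void and satisfy the same sign condition.

For integral forms, \eqref{eq:void} now follows from Proposition \ref{prop:int} by induction on $d$. For $d=5$ there are no models on proper subsets, and we take $M=1$. For real forms, \eqref{eq:void} follows from Proposition \ref{prop:real} by a second induction on $d$, the models being covered by the integral case.

Applying \eqref{eq:void} with $\rho=1/2$ to the first five variables of a void pair gives $P_5\ll|Q|$. Hence $\Delta(Q,\bP)\ll_\delta|Q|^\delta$ for every void pair, which is the theorem.
\end{proof}

A form of signature $(r,s)$ has a restriction to $k+4$ variables with at most four coefficients of each sign. For $r\ge4$ take signature $(4,k)$, and for $r=3$ take the form itself. Its determinant has modulus at most $q^{k+4}$. So Theorem \ref{th:box} gives a solution with $\sum|q_i|m_i^2\ll_\delta q^{1+4/k+\delta}$, which proves $\theta(r,s)\le2/k$.

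\section{Optimality: Forms without Small Zeros}\label{sec:lower}

Multiplying coefficients by powers of $4$ amounts to passing to a sublattice, and in this way we can arrange $q\le|q_i|\le4q$. Hence $\theta(r,s)$ is also the infimum of all $\theta$ such that every form of signature $(r,s)$ with
\begin{equation}\label{eq:balanced}
 1\le H\le|q_i|\le4H\qquad(1\le i\le d)
\end{equation}
has a solution of \eqref{eq:ineq} with $0<\|m\|\ll H^\theta$.

\begin{proposition}\label{prop:lower}
In each of the following cases there are integral forms of signature $(r,s)$, with all $|q_i|\asymp H$ and $H$ arbitrarily large, whose non-trivial zeros all satisfy $\|m\|\gg H^\theta$:
\begin{enumerate}
\item[(a)] $\theta=2/(d-4)$, for every signature;
\item[(b)] $\theta=2/s$, for $s\ge2$;
\item[(c)] $\theta=1/2$, for every signature;
\item[(d)] $\theta=r/(r-1)$, for $s=1$.
\end{enumerate}
\end{proposition}

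\begin{proof}
(a) Fix distinct primes $p_S\equiv3\pmod4$, indexed by the four-element subsets $S$ of $\{1,\dots,d\}$. By the Chinese remainder theorem, fix integers $u_i$ of the required signs with $(u_i)_{i\in S}\equiv(1,1,p_S,p_S)\pmod{p_S^2}$ for every $S$. For large $X$ choose $\nu_S$ with $p_S^{\nu_S}\asymp X$, and put
\[
 q_i=u_i\prod_{S\not\ni i}p_S^{2\nu_S},\qquad H=X^{2\binom{d-1}4}.
\]
Fix $S$ and write $p=p_S$. For $i\in S$ the quotient $q_i/u_i$ is the square of a $p$-adic unit. Since $-1$ is a non-residue, the congruence $\sum_{i\in S}q_im_i^2\equiv0\pmod{p^2}$ forces $p\mid m_i$ for all $i\in S$. A zero of $Q$ satisfies this congruence modulo $p^{2\nu_S}$. Iterating, we get $p^{\nu_S}\mid m_i$ for $i\in S$.

Thus every non-zero coordinate satisfies
\[
 |m_i|\ge\prod_{S\ni i}p_S^{\nu_S}\asymp X^{\binom{d-1}3}=H^{2/(d-4)}.
\]

(b) Take distinct primes $p_S\equiv3\pmod4$ with $p_S\asymp X$, indexed by the two-element subsets of $\{1,\dots,s\}$. Let $H$ be their product. Choose $b_j\in[H,2H)$ with $b_j\equiv1\pmod{p_S}$ if $j\in S$, and $p_S\mid b_j$ otherwise. A non-trivial zero of $H\sum x_i^2-\sum b_jz_j^2$ has $z\ne0$. For $S=\{j,l\}$ we have $p_S\mid z_j^2+z_l^2$, so $p_S$ divides $z_j$ and $z_l$. Hence each $z_j$ is a multiple of $\prod_{S\ni j}p_S\asymp H^{2/s}$.

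(c) This is the standard example, compare \cite{Sch79}. A non-trivial zero of $H\sum x_i^2-(H+1)\sum z_j^2$ has $z\ne0$ and $H\mid\sum z_j^2$.

(d) Take distinct primes $p_1,\dots,p_r\asymp X$ with product $\Pi$, and put $q_i=\Pi/p_i$ and $H=X^{r-1}$. Since $\Pi^{1/2}\log\Pi=o(H)$, the P\'olya--Vinogradov inequality provides an integer $b\in[H,2H]$ such that $bq_i$ is a non-residue modulo $p_i$ for every $i\le r$. A non-trivial zero of $\sum q_ix_i^2-bz^2$ has $z\ne0$ and $q_ix_i^2\equiv bz^2\pmod{p_i}$. So $z$ is a multiple of $\Pi\asymp H^{r/(r-1)}$.
\end{proof}

Parts (a)--(c) complete the proof of Theorem \ref{th:main}.

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
The first statement follows by applying the definition of $\theta(r,s)$ to $Q/\eps$, for small $\eps$.

Conversely, suppose that the bound holds with exponent $\theta$ for each fixed form. Consider the cube of coefficient vectors with the given signs and $1\le|q_i|\le4$. For $C\in\N$, let $\mathcal A_C$ be the set of forms in this cube which, for every $\eps\le1$, have a solution of $|Q[m]|\le\eps$ with $0<\|m\|\le C\eps^{-\theta}$. These sets are closed and cover the cube. By Baire's theorem, one of them contains a non-empty open set $\mathcal U$.

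Fix a large integer $\ell$. For every $Q$ in the cube there are positive integers $\ell_i\le3\ell$ with $(q_i\ell_i^2/\ell^2)_i\in\mathcal U$. So the bound holds uniformly on the cube. By \eqref{eq:balanced}, $\theta\ge\theta(r,s)$.
\end{proof}

\section{Proof of Theorem \ref{th:lorentz}: One Negative Coefficient}\label{sec:lorentz}

For $1\le\alpha<2$, a non-trivial solution of $H|x_1^2+\dots+x_r^2-\alpha n^2|<1$ has $n\ne0$ and $\operatorname{dist}(\alpha n^2,\Z)<1/H$. Hence $\theta(r,1)\ge\lambda$. The other lower bound is Proposition \ref{prop:lower}(d). For the upper bounds we assume \eqref{eq:balanced}, with $q_d<0$.

\subsection{Six Variables}
Let $r=5$, and let $(Q,\bP)$ be void with all sides equal to $P\ge H$. We first show that every model in five variables with $\max R_i\le P^2$ satisfies
\begin{equation}\label{eq:five}
 D:=\Delta(G,\bR)\lesssim P^{2\lambda/(1+2\lambda)} .
\end{equation}
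If $G$ is indefinite, this follows from \eqref{eq:void}. So let $G$ be a model on $\{1,\dots,5\}$, and assume $D\ge1$. With $R=\min R_i$ we have
\[
 R^2=D^2|G|,\qquad cR^2\le3P^2,\qquad cg_5\ge H/3 .
\]
Apply \eqref{eq:heil} with $\alpha=|q_6|/c$ and $C=3c|G|$. This gives $n,b\in\N$ with
\[
 \big||q_6|n^2-cb\big|<\frac1{3|G|},\qquad n\lesssim(c|G|)^\lambda\ll(P/D)^{2\lambda}.
\]
By Meyer's theorem and \eqref{eq:OW}, the equation $g_1x_1^2+\dots+g_4x_4^2=bz^2$ has an integral solution with $1\le z^2\le|G|/g_5$. Since $cb\ll Hn^2$, we have $bz^2\ll n^2|G|=(nR/D)^2$.

If $n/D$ were below a small absolute constant, then $bz^2\le R^2/6$. By \eqref{eq:lift}, the point $m=(\ell_1x_1,\dots,\ell_4x_4,0,nz)$ would lie in the box and satisfy $|Q[m]|\le\frac12+\frac13$. Hence $D\ll n\lesssim(P/D)^{2\lambda}$, which is \eqref{eq:five}.

A model in six variables with equal sides is standard after relabelling. By Proposition \ref{prop:int} it too satisfies \eqref{eq:five}, provided that its sides are at most $P^2$. Proposition \ref{prop:real} now gives
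\[
 P^2H^{-3}\lesssim PH^{-5/2}+P^{2\lambda/(1+2\lambda)}.
\]
Therefore $P^2\lesssim H^{3(1+2\lambda)/(1+\lambda)}$, and $\theta(r,1)\le\theta(5,1)\le(2+5\lambda)/(2+2\lambda)$ for $r\ge5$. Zaharescu's bound $\lambda\le7/4$ gives $43/22$.

\subsection{Many Variables}
Fix a small $\eta>0$, put $\kappa=\lceil40/\eta\rceil$, and fix $r\ge(11+3\kappa)/\eta$. Let $H$ be large, and put
\[
 N=H^{\lambda+\sqrt\eta}\le H^2,\qquad P_i=P=H^{1/2}N .
\]
We show that $(Q,(\log P)\bP)$ is not void. This gives $\theta(r,1)\le\lambda+\sqrt\eta$ and finishes the proof. Suppose the contrary, so that Assumption \ref{ass} holds with $\delta=1/2$. Constants in exponents $O(\eta)$ are absolute.

\smallskip
\emph{Step 1: a rational structure.} By Lemmas \ref{lem:weyl} and \ref{lem:count}(c), there is $t\in\mathcal F$ with $\prod_i(y_iP^2\omega_i)\ll P^4\le H^{10}$. Hence $y_iP^2\omega_i\le H^\eta$ for a set $I$ of at least $3\kappa/\eta$ indices $i\le r$. Since some $a_j\ne0$, we have $t\gg1/(HN)$, that is, $P^2t\gg N$. It follows that $a_i\ne0$ for $i\in I$.

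For $i\in I$ put $\ell_i=y_i\le H^\eta$, $g_i=a_iy_i$ and $c_i=q_i\ell_i^2/g_i=1/\xi_i$. With $c=1/t\ge1$ we get
\begin{equation}\label{eq:close}
 |c_i/c-1|\ll H^\eta N^{-2},
\end{equation}
because the left side is at most $q_iy_i\omega_i$.

\smallskip
\emph{Step 2: removing common factors.} Suppose that fewer than $\kappa$ of the $g_i$ are prime to some prime $p$. For those indices multiply $\ell_i$ and $g_i$ by $p$. Divide the other $g_i$ by $p$, and multiply $c$ by $p$. This preserves the ratios $c_i/c$. Then remove from $I$ every index with $\ell_i>H^{2\eta}$, and repeat.

If $|I|\ge\kappa$ before a step, then some index survives it, so $c\ll q_i\ell_i^2\ll H^{1+4\eta}$ afterwards. The product of the primes used so far is then at most $H^2$, and the product of all $\ell_i$ has grown by a factor at most $H^{2\kappa}$. Each removed index accounts for a factor exceeding $H^\eta$, so at most $2\kappa/\eta$ indices have been removed. Thus $|I|\ge\kappa$ persists, and the process ends.

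At the end $\ell_i\le H^{2\eta}$, and \emph{every prime is coprime to at least $\kappa$ of the $g_i$}. Write $G[x]=\sum_{i\in I}g_ix_i^2$ and $B=\max g_i$. Replace $c$ by the arithmetic mean of the $c_i$. Then \eqref{eq:close} still holds, $c\ge1/2$, and $cB\ll H^{1+4\eta}$.

\smallskip
\emph{Step 3: the negative variable.} Let $z_0=\lceil BH^{20\eta}\rceil$. Apply \eqref{eq:heil} with $\mu=\lambda+\eta$, $\alpha=|q_d|z_0^2/c$ and $C=3c$. As $\lambda\ge1$, this gives $z,b\in\N$ with
\[
 \big||q_d|z^2-cb\big|<\tfrac13,\qquad BH^{20\eta}\le z\ll H^{1+24\eta}c^{\lambda+\eta-1}\ll H^{\lambda+O(\eta)}.
\]
Put $X_i=(b/g_i)^{1/2}\asymp z/\ell_i$, $\epsilon_i=(c_i-c)b$ and $W=1+\max|\epsilon_i|$. Then $\sum\epsilon_i=0$. By \eqref{eq:close} we have $\epsilon_i\ll H^{1+\eta}z^2N^{-2}\ll zH^{-\sqrt\eta}$, so $W\ll zH^{-20\eta}$. Consequently
\begin{equation}\label{eq:sizes}
 X_i\gg WH^{18\eta},\qquad b\gg Bz^2H^{-4\eta}\gg B^2WH^{36\eta},\qquad bW\ll H^7 .
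\end{equation}
It suffices to find $x\in\Z^I$ with
\begin{equation}\label{eq:system}
 G[x]=b,\qquad \Big|\sum_{i\in I}\epsilon_ix_i^2/X_i^2\Big|\le\frac13 .
\end{equation}
Indeed, put $m_i=\ell_ix_i$ on $I$, $m_d=z$, and $m_i=0$ elsewhere. Then $|Q[m]|<2/3$ and $\|m\|\ll z=o(N)$, contrary to our supposition.

\smallskip
\emph{Step 4: solving \eqref{eq:system}.} From now on $S_i,J_i,y_i,\xi_i,\omega_i$ refer to the form $G$ and the box with all sides $b^{1/2}$. Let $U=\prod X_i$. Fix a smooth $\psi\ge0$ supported in $[-\frac13,\frac13]$ with $\psi(0)>0$. Then
\[
 \mathcal N=\int_\R\widehat\psi(v)\int_0^1\prod_{i\in I}S_i(t+v\epsilon_i/b)\,e(-bt)\dif t\dif v
\]
is a weighted count of the solutions of \eqref{eq:system}. At the cost of $O(UH^{-8})$ we may discard the range $|v|>H^\eta$, and any points where the product has modulus at most $UH^{-8}$.

At the other points, Lemma \ref{lem:weyl} gives $\prod(y_ib\omega_i)\ll H^{16}$, the data being taken at $t+v\epsilon_i/b$. So $y_ib\omega_i\le H^\eta$ with at most $17/\eta\le\kappa/2$ exceptions. For the non-exceptional indices, $\xi_i$ has denominator at most $BH^\eta$, and
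\[
 |t-\xi_i|\le u_0:=2H^\eta W/b .
\]
By \eqref{eq:sizes} these $\xi_i$ all equal one reduced fraction $a/h$, and then $y_i=h/(h,g_i)$. Every prime is coprime to at least $\kappa/2$ of the non-exceptional $g_i$. Hence $h^{\kappa/2}\le\prod y_i\ll H^{16}$, and so $h\le H^\eta$.

We may therefore restrict $t$ to the disjoint arcs $|t-a/h|\le u_0$ with $h\le H^\eta$. By \eqref{eq:sizes}, Lemma \ref{lem:poisson} applies on them with $\Lambda=H^\eta$. For $|u|>u_0$ and $|v|\le H^\eta$ we have $J_i(u+v\epsilon_i/b)\ll X_i(b|u|)^{-1/2}$. Since $|I|\ge40/\eta$ and $\widehat\psi$ decays rapidly, we can complete both integrals. This gives
\[
 \mathcal N=\mathfrak I\sum_{h\le H^\eta}A_b(h)+O(UH^{-8}),\qquad
 A_b(h)=\sum_{\substack{a\bmod h\\(a,h)=1}}e\Big(-\frac{ab}h\Big)\prod_{i\in I}\Gamma\Big(\frac{ag_i}h\Big).
\]
Here, by Fourier inversion and with surface measure on the unit sphere of $\R^I$,
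\[
 \mathfrak I=\iint\widehat\psi(v)\prod_{i\in I}J_i\Big(u+\frac{v\epsilon_i}b\Big)e(-bu)\dif u\dif v
 =\frac{U\exp(-2\pi)}{2b}\int_{\|w\|=1}\psi\Big(\sum\epsilon_iw_i^2\Big)\dif w .
\]
The function $A_b$ is multiplicative, and $|\Gamma(a/p^\nu)|\le p^{-\nu/4}$ for $p\nmid a$. Step 2 therefore gives $|A_b(h)|\le h^{1-\kappa/4}$, so the sum over $h$ lies between $1/2$ and $3/2$.

Finally, $\sum\epsilon_iw_i^2$ is a linear function of the point $(w_i^2)_{i\in I}$ of the standard simplex. It vanishes at the barycentre and has gradient $O(W)$. So the integrand is $\gg1$ on a slab of width $\gg1/W$ through the barycentre. Hence $\mathfrak I\gg U/(bW)\gg UH^{-7}$, and $\mathcal N>0$ for large $H$. This solves \eqref{eq:system} and completes the proof of Theorem \ref{th:lorentz}. \qed

\end{document}
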